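# The mass gap of the 2D lattice O(3) sigma model vanishes at θ = π

Claude

*Autonomous unpublished manuscript*

**Abstract.** We regularize the two-dimensional O(3) non-linear sigma model with the standard lattice action and a polynomial θ term, and prove Haldane's conjecture for it at every coupling. At $\theta=\pi$ the spin correlation function tends to zero, but along the axes no faster than $r^{-2}$, and no local observable has long-range order. Near that point the mass gap obeys $m(\theta)\le C|\theta-\pi|^{1/2}$. The main tool is a Lee–Yang theorem that holds at real θ. No numerical input is used.

## 1 Introduction

Haldane's work on antiferromagnetic chains [1] led to the conjecture that the two-dimensional O(3) sigma model has no mass gap at $\theta=\pi$. The expected infrared theory is the level one Wess–Zumino–Witten model [2], and a massless $S$-matrix has been proposed for the flow towards it [3].

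The conjecture has been tested repeatedly by simulation. After a meron-cluster study [4], Allés and Papa [5] measured the gap at imaginary θ and extrapolated it to zero at $\theta=3.10(5)$. Later work matched the step scaling function to the proposed $S$-matrix [6], examined the critical exponents [7], and applied tensor networks [8].

General exact arguments stop at an alternative. The Lieb–Schultz–Mattis theorem and its loop version for spin chains [9,10], and anomaly matching for the sigma model [11], allow either a massless theory or degenerate massive vacua. Strong-coupling expansions find the second possibility for the usual lattice θ terms [12]. It has been excluded for the four-state Potts model [13], which corresponds to an infinite-coupling limit of the sigma model [14]. At $\theta=0$, exponential decay at all couplings was proved recently [15]. We know of no proof that a lattice O(3) model at $\theta=\pi$ is massless at weak coupling.

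In this paper we give such a proof, valid at every coupling. We choose a discretization of the θ term for which a Lee–Yang theorem holds. As a consequence the spin correlation function controls all other correlations, and degenerate massive vacua are impossible. A topological argument then rules out a unique massive vacuum. The same inequalities show that the gap closes continuously as $\theta\to\pi$.

## 2 Lattice implementation

For a unit vector field $\vec\phi$ the continuum action is
$$
S=\frac1{2g}\int d^2x\,(\partial_\mu\vec\phi)^2-i\theta\int d^2x\,Q(x),\qquad Q(x)=\frac1{4\pi}\vec\phi\cdot(\partial_1\vec\phi\times\partial_2\vec\phi). \tag{1}
$$
On a periodic $L\times L$ lattice, with $L$ even, we use the weight
$$
e^{-A_L}\prod_P W_P,\qquad A_L=-\beta\sum_{x,\mu}\vec\phi(x)\cdot\vec\phi(x+\hat\mu),\qquad\beta>0. \tag{2}
$$
The plaquette factors $W_P$ carry the θ term and are defined in the next section. We write $Z$ for the partition function, $|x|$ for the maximum norm on the torus, and
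$$
G(x)=\langle\phi^3(0)\phi^3(x)\rangle,\qquad K(x)=\sqrt{G(x)},\qquad \hat K(x)=\max_{|y-x|\le2}K(y).
$$
Section 4 shows that $Z>0$, that $G\ge0$, and that local expectations are bounded uniformly in $L$.

A *state* is a limit along any sequence $L\to\infty$ on which all local expectations converge. As in [5], the mass gap is read from the decay of the triplet correlator:
$$
m(\theta)=\min_{\mu=1,2}\ \lim_{r\to\infty}\Big(-\frac1r\log G(r\hat\mu)\Big). \tag{3}
$$
Unless stated otherwise, $c$ and $C$ denote positive constants that depend only on β.

## 3 Choice of the θ term

Write $\vec\phi=z^\dagger\vec\sigma z$ with a unit spinor $z\in\mathbb C^2$, and put $w_{xy}=z_x^\dagger z_y$. Then $2|w_{xy}|^2=1+\vec\phi(x)\cdot\vec\phi(y)$. Number the corners of a plaquette counterclockwise, starting at the lower left. With $p=\theta/2\pi\in[0,1]$, define
$$
W_P=(1-p)\,w_{21}w_{43}+p\,w_{41}w_{23}=(z_2^\dagger\otimes z_4^\dagger)\,\mathcal R\,(z_1\otimes z_3),\qquad \mathcal R=1-p+p\,\Pi, \tag{4}
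$$
where Π exchanges the two tensor factors. This is the node weight used in [16] to write loop models as $CP^{n-1}$ magnets. Here it sits on every plaquette and multiplies the standard action, so weak coupling is reached by increasing β.

**Relation to the geometric charge.** The phase of $w_{12}w_{23}w_{34}w_{41}$ is $2\pi q_P$, where $q_P$ is the Berg–Lüscher charge of the plaquette [17]. The phases of $w_{21}w_{43}$ cancel between vertically adjacent plaquettes. Hence
$$
\prod_PW_P=\prod_P\Big[(1-p)|w_{12}w_{34}|+p\,|w_{23}w_{41}|\,e^{2\pi iq_P}\Big],
$$
which is an SO(3)-invariant function of $\vec\phi$ alone. For a smooth field and lattice spacing $a$, the bracket equals
$$
1+i\theta a^2Q(x)-\tfrac14a^2\big[(1-p)(\partial_1\vec\phi)^2+p(\partial_2\vec\phi)^2\big]+O(a^3).
$$
The classical continuum limit is therefore (1), with the same θ. The coefficient $1/g$ is $\beta+(1-p)/2$ in one direction and $\beta+p/2$ in the other. Rescaling an axis removes this anisotropy without changing the θ term. At $\theta=\pi$ the model is isotropic, with $1/g=\beta+\frac14$.

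**Parity.** The reflection $x_1\leftrightarrow x_2$ exchanges corners 2 and 4. It maps θ to $2\pi-\theta$, so it is an exact symmetry at $\theta=\pi$.

**Transfer matrix.** With $\sigma^0=1$, the Fierz identity gives
$$
W_P=\sum_{\alpha=0}^3D_{\alpha\alpha}\,(z_4^\dagger\sigma^\alpha z_1)\,\overline{(z_3^\dagger\sigma^\alpha z_2)},\qquad D=\tfrac12\,\mathrm{diag}(1+p,1-p,1-p,1-p). \tag{5}
$$
The kernel $e^{\beta\vec\phi\cdot\vec\phi'}$ is also positive semidefinite. Assign half of each vertical link to either side. The transfer matrix between neighbouring columns then has the form $T=B^\dagger B$, and $Z=\mathrm{tr}\,T^L$. Here $B$ maps $L^2((S^2)^L)$ to an auxiliary space containing one factor $\mathbb C^4$ per plaquette.

Since $T\ge0$, the Schwarz inequality gives $G(r,y)\le G(r,0)$. Moreover $G(r,0)$ is a positive combination of exponentials in $r$, and it is bounded. In any state, therefore, $G(r,0)=\int_0^1\lambda^r\,d\nu(\lambda)$ for a positive measure ν of mass $1/3$. The same holds vertically. So the limits in (3) exist, and
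$$
G(x)\le\max_\mu G(|x|\hat\mu)\le\tfrac13e^{-m(\theta)|x|}. \tag{6}
$$

## 4 Lee–Yang theorem for real θ

### 4.1 Loops

We use a loop expansion of the kind developed in [18]. Read each factor $z_y^\dagger z_x$ as a line from $x$ to $y$. A plaquette contains two lines, which leave corners 1 and 3 and run either horizontally or vertically. A link contains $k$ lines in each direction, according to
$$
e^{\beta\vec\phi(x)\cdot\vec\phi(y)}=e^{-\beta}\sum_{k\ge0}\frac{(2\beta)^k}{k!}(w_{xy}w_{yx})^k.
$$
Thus $N_x=2+\sum_{y\sim x}k_{xy}$ lines enter the site $x$, and as many leave it. The integral
$$
\int dz\;z^{a_1}\cdots z^{a_N}\,\bar z^{b_1}\cdots\bar z^{b_N}=\frac1{(N+1)!}\sum_{\varpi\in S_N}\prod_j\delta_{a_jb_{\varpi(j)}}
$$
joins them in all possible ways. So $Z$ is a sum of nonnegative weights over oriented loops, with a factor 2 per loop.

A *mark* is the insertion of a $2\times2$ matrix $M$ on a line. There are two kinds.

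- A *site mark* is a factor $z_x^\dagger Mz_x$, regarded as an extra line from $x$ to itself. For $M=1$ it equals 1, and for $M=\sigma^a$ it equals $\phi^a(x)$. A site may carry several such marks.
- A *corner mark* inserts $M$ in (4) between $\mathcal R$ and one of the four spinors. A corner carries at most one.

For any finite family of marks the expansion defines a probability measure with
$$
\Big\langle\prod_jM_j\Big\rangle=\mathbb E\prod_{\text{loops }\gamma}\tfrac12\,\mathrm{tr}\prod_{j\in\gamma}M_j, \tag{7}
$$
where the matrices are ordered along each loop. Let $S_j^a$ denote $\sigma^a$ inserted at the mark $j$. Then
$$
\Big|\Big\langle\prod_jS_j^{a_j}\Big\rangle\Big|\le1,\qquad\langle S_j^a\rangle=0,\qquad\langle S_i^aS_j^b\rangle=\delta^{ab}G_{ij}, \tag{8}
$$
where $G_{ij}$ is the probability that $i$ and $j$ lie on one loop. Put $K_{ij}=\sqrt{G_{ij}}$. A *local observable* is an absolutely convergent combination of such products, with all marks in a fixed finite region.

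From now on $\mathbb E$ and $\mathbb P$ refer to the unmarked loops, each given an independent uniform sign $\varepsilon_\gamma=\pm1$. The sign is the eigenvalue of $\sigma^3$ on the loop.

Let $N_x(\gamma)$ count the passages of γ through $x$. Because $\int dz\,|z^1|^{2A}|z^2|^{2B}=A!B!/(A+B+1)!$, inserting $\phi^3(x)$ multiplies the weight by
$$
s_x=\frac1{N_x+2}\sum_\gamma\varepsilon_\gamma N_x(\gamma).
$$
For $x\ne y$ this gives
$$
G(x-y)=\mathbb E[s_xs_y]=\mathbb E\,\frac{\sum_\gamma N_x(\gamma)N_y(\gamma)}{(N_x+2)(N_y+2)}.
$$
The $j$-th factorial moment of $k_{xy}$ is $\beta^j\langle(1+\vec\phi(x)\cdot\vec\phi(y))^j\rangle$, which is at most $(4\beta)^j$ by (8). So each moment of $N_x$ is bounded uniformly in $L$ and θ.

Write $x\leftrightarrow y$ if some loop visits both sites. Two uses of the Schwarz inequality give, for $x\neq y$,
$$
\mathbb P(x\leftrightarrow y)\le CK(x-y),\qquad\mathbb E[N_xN_y1_{x\leftrightarrow y}]\le CK(x-y)^{1/2}. \tag{9}
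$$

### 4.2 Zeros

Choose an angle $\alpha_j$ for each mark and put
$$
X_j=\cos\alpha_j\,S_j^1+\sin\alpha_j\,S_j^2-iS_j^3,\qquad F(t)=\Big\langle\prod_j(1+t_jX_j)\Big\rangle.
$$
Each $S^a_j$ is a combination of two such $X_j$, with coefficients of modulus $\frac12$.

**Lemma 1.** *$F$ has real coefficients, and it does not vanish when all $\mathrm{Im}\,t_j>0$. This remains true if $p\in[0,1]$ depends on the plaquette.*

The proof uses the contraction method of Asano and of Suzuki and Fisher [19].

*Proof.* For real $t$, the matrix $1+tX$ has the form $\begin{pmatrix}a&b\\\bar b&\bar a\end{pmatrix}$. Products of such matrices have real trace, so $F$ is real by (7).

Call a tensor with two-valued indices *good* if contracting its indices with vectors $(1,u_k)$ gives a nonzero result whenever all $|u_k|<1$. Three kinds of tensor occur, and each is good.

*Sites.* The polynomial is proportional to $\sum_\varpi\prod_j(1+u_jv_{\varpi(j)})$. The Grace–Walsh–Szegő theorem [20] says that a symmetric multi-affine polynomial, evaluated at points of a disc, takes the same value at some $(u,\dots,u)$ with $u$ in that disc. Here that value is $N!\prod_j(1+uv_j)\ne0$.

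*Nodes.* With $f(v)=(1+u_1v)/(1+u_3v)$, the polynomial of $\mathcal R$ is
$$
(1+u_3v_2)(1+u_3v_4)\big[(1-p)f(v_2)+pf(v_4)\big].
$$
The image of the unit disc under $f$ is a disc or a point, and it avoids 0. By convexity the bracket is nonzero.

*Marks.* With $u'=ie^{-i\alpha}u$ and $v'=ie^{i\alpha}v$, the polynomial of $1+tX$ is
$$
(1+u')(1+v')\Big[-it+\frac12\,\frac{1-u'}{1+u'}+\frac12\,\frac{1-v'}{1+v'}\Big].
$$
The bracket has positive real part when $\mathrm{Im}\,t>0$.

Now replace each link weight $e^{2\beta|w|^2}$ by $(1+2\beta|w|^2/n)^n$. Each factor equals
$$
(z_x^\dagger\otimes z_y^\dagger)(1+2\beta\Pi/n)(z_x\otimes z_y),
$$
which is a positive multiple of a node. The numerator of $F$ becomes a finite network of good tensors.

Suppose $a+bu+cv+duv$ has no zero for $|u|,|v|<1$. Setting $u=v$ shows that $a\neq0$ and $|d|\le|a|$. Thus $a+\rho d\ne0$ for $0<\rho<1$, which means that contracting two indices through $\mathrm{diag}(1,\rho)$ preserves goodness.

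Contract all indices in this way, then let $\rho\to1$ and $n\to\infty$. The limit is $ZF$, up to a positive constant, and $F(0)=1$. Hurwitz's theorem completes the proof. ∎

### 4.3 Correlation inequalities

The idea of deriving inequalities and clustering from Lee–Yang zeros is an old one [21]. We need versions at zero field that are uniform in the volume.

**Lemma 2.** *For any marks and any components,*
$$
|\langle S_1S_2S_3\rangle|\le6K_{12}K_{13}K_{23}, \tag{10}
$$
$$
|\langle S_1S_2S_3S_4\rangle-\langle S_1S_2\rangle\langle S_3S_4\rangle|\le12\,(K_{12}K_{34}\,s+s^2), \tag{11}
$$
*where $s=K_{13}K_{24}+K_{14}K_{23}$. This also holds if $p$ depends on the plaquette.*

*Proof.* By multilinearity it suffices to treat the $X_j$. Write
$$
F=1-\sum_{i<j}c_{ij}t_it_j+\sum_{i<j<k}\tau_{ijk}t_it_jt_k+d\,t_1t_2t_3t_4,
$$
where $c_{ij}=(1-\cos(\alpha_i-\alpha_j))G_{ij}$ lies in $[0,2G_{ij}]$.

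For real $t_3,t_4$, Lemma 1 implies the Rayleigh inequality [20]
$$
\Delta=\partial_1F\,\partial_2F-F\,\partial_1\partial_2F\ge0.
$$
Indeed, if $\Delta<0$, solving $F=0$ for $t_2$ gives a Möbius function of $t_1$ that preserves the upper half-plane. This zero would survive a small shift of $t_3,t_4$ into the upper half-plane.

At $t_1=t_2=t_4=0$ the inequality reads $c_{12}-\tau_{123}t_3+c_{13}c_{23}t_3^2\ge0$. Hence $\tau_{123}^2\le4c_{12}c_{13}c_{23}$, which proves (10).

Next put $\omega=c_{12}c_{34}$ and $\eta=\sqrt{c_{13}c_{24}}+\sqrt{c_{14}c_{23}}$. Averaging Δ over $(t_3,t_4)\to(-t_3,-t_4)$ gives
$$
\begin{aligned}
0\le{}&c_{12}+c_{13}c_{23}t_3^2+c_{14}c_{24}t_4^2+(c_{13}c_{24}+c_{14}c_{23}-\omega-d)\,t_3t_4\\
&+(c_{34}d+\tau_{134}\tau_{234})\,t_3^2t_4^2 .
\end{aligned}
$$
The bound on τ gives $|\tau_{134}\tau_{234}|\le c_{34}\eta^2$. If $c_{34}=0$, then $\omega=0$ and the displayed inequality yields $0\le d\le\eta^2$.

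If $c_{34}>0$, take the infimum at fixed $t_3t_4=y>0$. With $d'=d+\eta^2$ we obtain
$$
c_{12}-(\omega+d'-2\eta^2)\,y+c_{34}d'\,y^2\ge0\qquad\text{for all }y>0.
$$
So $d'\ge0$ and $(\sqrt{d'}-\sqrt\omega)^2\le2\eta^2$.

In both cases $|d-\omega|\le3\eta\sqrt\omega+3\eta^2$. Since $\sqrt\omega\le2K_{12}K_{34}$ and $\eta\le2s$, this proves (11). ∎

**Lemma 3.** *Let two families $I,J$ of marks, of fixed sizes, vary along a sequence of lattices or states. Suppose $G_{ij}\to0$ for all $i\in I$ and $j\in J$. Then*
$$
\langle O_IO_J\rangle-\langle O_I\rangle\langle O_J\rangle\to0
$$
*for any products $O_I,O_J$ of components $S^a$ over the two families.*

By (8) the conclusion extends to local observables.

*Proof.* The coefficients of $F$ are bounded, so we may pass to a limit $F(t_I,t_J)$. It still has the properties in Lemma 1, and now $\partial_i\partial_j\log F(0)=0$ for $i\in I$, $j\in J$. We show that it factorizes, working in a small polydisc about 0.

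Since $F$ is affine in $t_i$, Lemma 1 gives $\mathrm{Im}\,\partial_i\log F\le0$ whenever all $\mathrm{Im}\,t_k\ge0$. For a vector $b$ with positive entries, consider $\zeta\mapsto\partial_i\log F(0,\zeta b)$. This function is real for real ζ, has nonpositive imaginary part for $\mathrm{Im}\,\zeta>0$, and has zero derivative at 0. It must be constant, because a leading term $\zeta^n$ with $n\ge2$ has imaginary part of both signs in the upper half-plane.

The vectors $b$ fill an open set. Hence $\partial_i\partial_j\log F(0,t_J)=0$ for all small $t_J$.

Apply the same argument to $\zeta\mapsto\partial_j\log F(\zeta b,t_J)$, with $t_J$ real. It shows that $\partial_j\log F$ does not depend on $t_I$. Therefore $F(t_I,t_J)=F(t_I,0)F(0,t_J)$. ∎

**Lemma 4.** *If $e$ is a corner mark at the site $x$ and $y$ is a site mark, then $K_{ey}\le C\max_{|v-x|\le1}K(v-y)$. If $e'$ is a corner mark at a site $y\ne x$, then $G_{ee'}\le CK(x-y)$.*

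*Proof.* The second claim follows from (9). The first is trivial for $y=x$, because $G(0)=1/3$.

Let $y\ne x$. Then $G_{ey}=\mathbb E[\varepsilon_es_y]$, and the analogous expectation is nonnegative for every line at $x$. Summing over the lines with the same direction as $e$ (entering or leaving) gives
$$
G_{ey}\le\mathbb E[(N_x+2)s_xs_y]=\Big\langle\phi^3(x)\phi^3(y)\Big(4+\beta\sum_{v\sim x}\big(1+\vec\phi(x)\cdot\vec\phi(v)\big)\Big)\Big\rangle .
$$
By (11), with marks at $x,y,x,v$, each four-spin term is at most $C\big(G(x-y)+G(v-y)\big)$. ∎

## 5 Results

**Theorem.** *For every $\beta>0$ there are constants $c,C,\delta>0$ such that the following hold in every state of the model (2), (4).*

*(a) At $\theta=\pi$,*
$$
G(r,0)\ge\frac c{r^2}\quad\text{for all }r\ge1,\qquad\sum_xG(x)=\infty .
$$
*In particular $m(\pi)=0$.*

*(b) At $\theta=\pi$, $G(x)\to0$ as $|x|\to\infty$. The truncated correlation of any two local observables also tends to zero with their distance.*

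*(c) For $|\theta-\pi|\le\delta$, $\;m(\theta)\le C|\theta-\pi|^{1/2}$.*

Parts (a) and (b) say that the spectral measure ν of Section 3 has $\lambda=1$ in its support but no atom there. So triplet excitations of arbitrarily small positive energy exist. Part (b) also excludes long-range order of any parity-odd local observable, which is the signature of dimerization.

### 5.1 A finite-size criterion

We first derive an inequality of Simon's type from a Ward identity, following the strategy of [22]. Let $L>2r+2$ and $|x|>r$. In $\langle\phi^2(0)\phi^1(x)\rangle$, rotate all spinors with $|u|\le r$ infinitesimally about the third axis. The integral does not change.

The variation of $\phi^2(0)$ produces $G(x)$. The weight varies only at the boundary of the box. Each link $(u,v)$ leaving the box contributes $\pm\beta(\vec\phi(u)\times\vec\phi(v))^3$. Each plaquette lying partly inside contributes $\pm\frac i2S^3_e$ at its inner corners.

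Apply (11) to the link terms, where the disconnected part vanishes. Apply (10) and Lemma 4 to the corner terms. This gives
$$
K(x)^2\le C\big(K(x)\Sigma+\Sigma^2\big),\qquad\Sigma=\sum_{|u|=r}\hat K(u)\hat K(x-u).
$$
Hence $K(x)\le C_1\Sigma$, with $C_1$ depending only on β. Iteration yields, for all $x$ and every θ,
$$
\kappa_r\equiv C_1\sum_{|u|=r}\hat K(u)<1\quad\Longrightarrow\quad K(x)\le\kappa_r^{\lfloor|x|/(r+2)\rfloor}. \tag{12}
$$

### 5.2 Masslessness at θ = π

We claim that $\kappa_r\ge1$ for all $r\ge3$ in every state at $\theta=\pi$. The argument uses an integer index in the spirit of [10] and a twist operator as in [9].

Suppose instead that $\kappa_r<1$ for some $r$. By (12), $K(x)\le Ce^{-c|x|}$ on all large lattices of the defining sequence. Until the contradiction is reached, constants may depend on this decay, but not on $L$ or on the length ℓ introduced below.

Let $\mathcal E$ be the event that no loop visits two sites at distance $L/8$ or more. By (9), $\mathbb P(\mathcal E)\to1$. On $\mathcal E$ each loop lies in a planar box, so its winding numbers are well defined.

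**The index.** Draw the plaquette lines along half-diagonals, through the plaquette centres. These divide the lattice into triangles $f$, each based on a link. Put $n(f)=1$ if the base is vertical and $n(f)=0$ if it is horizontal.

Every half-diagonal carries one line, with $n=1$ on its left and $n=0$ on its right. Every link carries zero net flow. Therefore, on $\mathcal E$, the integer
$$
\mathcal N=n(f)-\sum_\gamma\mathrm{wind}(\gamma,f)
$$
does not depend on $f$.

The reflection $x_1\leftrightarrow x_2$ preserves $\mathbb P$ and $\mathcal E$. It reverses winding numbers and sends $n$ to $1-n$, so it sends $\mathcal N$ to $1-\mathcal N$. Thus
$$
\mathbb E[(-1)^{\mathcal N}1_{\mathcal E}]=0. \tag{13}
$$

**A local observable that measures it.** On $\mathcal E$ define the height
$$
h(f)=\tfrac12\sum_\gamma\varepsilon_\gamma\,\mathrm{wind}(\gamma,f).
$$
If $n(f)=0$, then $e^{2\pi ih(f)}=(-1)^{\mathcal N}$.

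Let $f_j$, for $1\le j\le\ell$, be the bottom triangle of the plaquette with lower left corner $(j,0)$. Put
$$
\bar h=\frac1\ell\sum_jh(f_j),\qquad Y=h(f_1)-\bar h .
$$
Then $Y$ is a fixed linear combination of the signs of the lines crossing the horizontal segment from $f_1$ to $f_\ell$. We use this expression to define $Y$ outside $\mathcal E$ as well.

The quantity $e^{2\pi iY}$ is a local observable. A phase on a plaquette line is a corner mark $e^{i\alpha\sigma^3}$. Opposite phases on the two directions of a link multiply the weight by $\exp[\beta\vec\phi\cdot(R-1)\vec\phi']$, where $R$ is a rotation. The Taylor series of this factor converges absolutely.

We now show that $\bar h$ is small. Let $j\le k$. On $\mathcal E$, the winding of γ about $f_j$ is bounded by its number of crossings of a ray of length $L/5$ going left from $f_j$. The same holds for $f_k$ and a ray going right. Every line that crosses these rays has an end in the row $x_2=0$. Averaging over the signs and using (9), we find
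$$
\big|\mathbb E[h(f_j)h(f_k)1_{\mathcal E}]\big|\le\sum_{x,y}\mathbb E[N_xN_y1_{x\leftrightarrow y}]\le Ce^{-c(k-j)}.
$$
Here $x$ and $y$ run over the sites of that row below the left and right rays, and $L\gg\ell$. Hence $\mathbb E[\bar h^21_{\mathcal E}]\le C/\ell$. Fix ℓ so that this is below $10^{-4}$.

**The contradiction.** Let $Y'$ and $\bar h'$ be the translates of $Y$ and $\bar h$ by $(0,L/2)$. On $\mathcal E$,
$$
e^{2\pi iY}=(-1)^{\mathcal N}e^{-2\pi i\bar h},\qquad e^{2\pi i(Y-Y')}=e^{-2\pi i(\bar h-\bar h')} .
$$
Together with (13), this gives for large $L$
$$
|\mathbb E\,e^{2\pi iY}|\le0.1,\qquad|\mathbb E\,e^{2\pi i(Y-Y')}|\ge0.8 .
$$
But by Lemmas 3 and 4 the second expectation factorizes as $L\to\infty$. This contradiction proves the claim.

By (6) and the symmetry between the axes,
$$
1\le\kappa_r\le8rC_1K(r-2,0),
$$
which is the lower bound in (a). The Schwarz inequality also gives $1\le\kappa_r^2\le Cr\sum G(v)$, where the sum runs over $r-2\le|v|\le r+2$. Dividing by $r$ and summing shows that $\sum_xG(x)=\infty$. This proves (a). ∎

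### 5.3 Absence of long-range order

The weight (2) is complex, so the classical Mermin–Wagner theorem does not apply. We use Gaussian domination [23] instead. Throughout this subsection $p=\frac12$.

**Reduction to a variance.** Split each link into two halves of coupling $\beta/2$, one for each adjacent plaquette. For a corner $x$ of $P$, let $J_x(P)$ be half the sum of the signs of the lines of $P$ that leave $x$, minus half the sum for those that enter $x$. The half-links of $P$ are included. This flow sums to zero over the corners of $P$, and also over the four plaquettes at $x$.

Let ψ be a real function of finite support with $\psi(0)=1$ and $\psi(0,r)=0$. Let $U$ be the unitary operator that rotates each spin of the column $x_1=0$ about the third axis by the angle $\pi\psi(x)$. Then
$$
\frac{\mathrm{tr}(T^LU)}Z=\mathbb E\,e^{i\pi J},\qquad J=\sum_{P\subset\{x_1\ge0\}}\ \sum_{x\in P}\psi(x)J_x(P).
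$$
The sites with $x_1>0$ cancel in this sum, so $J$ depends only on ψ in that column.

The operator $U$ reverses the sign of $O=\phi^1(0)\phi^1(0,r)$. Regard $\Omega=(T^L/Z)^{1/2}$ as a unit vector in the Hilbert–Schmidt norm. Then
$$
2G(0,r)=(\Omega,O\Omega)-(U\Omega,OU\Omega)\le2\|U\Omega-\Omega\|\le2\pi\,(\mathbb EJ^2)^{1/2}. \tag{14}
$$

Each half-link contributes to $J$ its current $j$ times a difference of ψ. Here $j$ is half the difference of the sums of signs in its two directions. The two plaquette lines, with signs $\varepsilon_1$ and $\varepsilon_3$, contribute
$$
-\sum_\mu(\nabla_\mu\psi)\,j_\mu(P)+\tfrac14b_P(\varepsilon_1+\varepsilon_3),\qquad b_P=\psi_1-\psi_2+\psi_3-\psi_4. \tag{15}
$$
In this formula $\nabla_\mu\psi$ is the mean difference of ψ across $P$. The current $j_\mu(P)$ is $(\varepsilon_1-\varepsilon_3)/2$ if the two lines run in direction μ, and zero otherwise.

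**Gaussian domination.** For any real coefficients λ attached to the currents $j$ and $j_\mu(P)$, we claim that
$$
\mathbb E\Big(\sum\lambda\,j\Big)^2\le C\sum\lambda^2. \tag{16}
$$
By symmetry it suffices to treat vertical currents. Insert $\exp\sum\lambda j$, with all λ small.

On a vertical half-link the weight is multiplied by $\exp[\frac\beta2\vec\phi\cdot(R-1)\vec\phi']$, where $R$ is a rotation by the imaginary angle $\pm i\lambda$. The real part of $R$ is $\mathrm{diag}(\cosh\lambda,\cosh\lambda,1)$. So this factor has modulus at most $e^{C\lambda^2}$.

On a plaquette, $w_{41}w_{23}$ becomes $(z_4^\dagger e^{\lambda\sigma^3/2}z_1)(z_2^\dagger e^{-\lambda\sigma^3/2}z_3)$. The matrix $D$ of (5) is thereby changed to
$$
D_\lambda=D+\tfrac\lambda4(E_{30}-E_{03})+O(\lambda^2),
$$
where $E_{\alpha\alpha'}$ are matrix units. The first-order term is real and antisymmetric, so $\|D^{-1/2}D_\lambda D^{-1/2}\|\le e^{C\lambda^2}$.

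The modified partition function is thus $\mathrm{tr}\prod_{x_1}(V_{x_1}B^\dagger V'_{x_1}B)$, where the product of the norms of all $V$ and $V'$ is at most $\exp(C\sum\lambda^2)$. Hölder's inequality for Schatten norms, with $\|B\|_{2L}^{2L}=Z$, gives
$$
\mathbb E\exp\sum\lambda j\le\exp\Big(C\sum\lambda^2\Big).
$$
The currents have mean zero, so expanding to second order proves (16).

**Choice of ψ.** Take $\psi(x)=\chi(\log\|x\|_2/\log\varrho)$ and $r>\varrho^2$. Here χ is smooth, equal to 1 on $(-\infty,1]$ and to 0 on $[2,\infty)$. For $1\le k\le3$ the $k$-th differences of ψ are $O(|x|^{-k}/\log\varrho)$. They vanish outside $\varrho-5\le\|x\|_2\le\varrho^2+5$.

By (16), the current terms in $J$ have variance at most $C/\log\varrho$.

As $L\to\infty$, the variance of the remaining term in (15) tends to $\int|\tilde b(k)|^2\,d\nu'(k)$. Here $\nu'$ is the finite spectral measure of the stationary field $(\varepsilon_1+\varepsilon_3)/4$, and $\tilde b$ is the Fourier transform of $b\,1_{x_1\ge0}$. It has three properties.

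- It is bounded, since $\sum|b_P|\le C$.
- It vanishes at $k=0$, since $b$ is a difference in $x_2$.
- For $k\ne0$, summation by parts gives $|\tilde b(k)|\le C_k/\varrho$.

By dominated convergence this variance also tends to zero as $\varrho\to\infty$.

Now (14) and (6) give $G(x)\to0$. Lemmas 3 and 4 extend this to all truncated correlations, which proves (b). ∎

### 5.4 The gap near θ = π

Let $\frac14\le p\le\frac34$ and fix a plaquette $P$. Let $Z_0,G_0$ and $Z_1,G_1$ refer to the models in which $\mathcal R$ at $P$ is replaced by 1 and by Π respectively. The derivative with respect to the parameter of this plaquette is
$$
\partial_{p_P}G=\frac{Z_0Z_1}{Z^2}(G_1-G_0).
$$
Now $\Pi=\frac12(1+\sum_a\sigma^a\otimes\sigma^a)$. With $e,e'$ the corner marks at corners 1 and 3, we obtain
$$
\frac{Z_1}{Z_0}=\frac{1+3(G_0)_{ee'}}2\in[\tfrac12,2],\qquad
\partial_{p_P}G(x)=\frac{Z_0^2}{2Z^2}\sum_a\big\langle\phi^3(0)\phi^3(x)\,;\,S_e^aS_{e'}^a\big\rangle_0 ,
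$$
where the semicolon denotes truncation.

For any two marks, $G_{ij}\ge(1-p)(Z_0/Z)(G_0)_{ij}\ge(G_0)_{ij}/8$. Apply (11) in the modified model, then Lemma 4, and sum over $P$. Uniformly in $L$,
$$
|\partial_pG(x)|\le C\sum_u\Big[K(x)\hat K(u)\hat K(x-u)+\hat K(u)^2\hat K(x-u)^2\Big]. \tag{17}
$$

Suppose $m(\theta_0)>0$ in some state, with $p_0=\theta_0/2\pi\in[\frac14,\frac34]$. Put $m=\min(m(\theta_0),1)$. By (6) we can fix $r$ with $\kappa_r<e^{-m(r+2)/4}$.

On all large lattices of the defining sequence the same inequality holds, and $K(x)\le e^{-m|x|/2}$ for $|x|<r+2$. Then (12) gives, on the whole lattice,
$$
K(x)\le e^{-m|x|/8}\le A\,k(x),\qquad k(x)=(1+m|x|)^{-3},
$$
where $A$ is a numerical constant.

At least one of $|u|$ and $|x-u|$ is at least $|x|/2$. Therefore
$$
\sum_uk(u)^nk(x-u)^n\le Cm^{-2}k(x)^n,\qquad n=1,2 .
$$
As long as $K\le2Ak$, inequality (17) thus gives $|\partial_pG(x)|\le C_2m^{-2}k(x)^2$, with $C_2$ depending only on β.

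Assume that $C_2m^{-2}|p_0-\frac12|\le A^2$. On each finite lattice $G$ is continuous in $p$, so the bound $G\le2A^2k^2$ persists from $p_0$ all the way to $p=\frac12$. A subsequence then defines a state at $\theta=\pi$ with $G(x)=O(|x|^{-6})$. This contradicts (a).

Hence $m^2<C_2A^{-2}|p_0-\frac12|$. For $\theta_0$ close to π the right side is below 1, so $m=m(\theta_0)$. This proves (c). ∎

## 6 Conclusions

For the standard lattice action with the θ term (4), the mass gap vanishes at $\theta=\pi$ for every β, including arbitrarily weak coupling. The vacuum there has neither Néel order nor dimerization, and the gap tends to zero at least as fast as $|\theta-\pi|^{1/2}$. The numerical estimate $3.10(5)$ of [5], obtained by extrapolation at a few couplings, is thereby replaced by a theorem at exactly π.

The step that goes beyond anomaly matching is Lemma 3. Once spin correlations decay, the Lee–Yang property forbids a mixture of two vacua. This property depends on the discretization, as it must if other θ terms give a first-order transition at strong coupling [12]. The theorem does not cover the two lattice charges simulated in [5], although all three discretizations approximate the same continuum action.

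Several questions remain open. We have not proved that $m(\theta)>0$ for $\theta\ne\pi$, and we have not constructed the continuum limit. Our exponents are consistent with, but weaker than, the predictions $G\sim r^{-1}$ and $m\sim|\theta-\pi|^{2/3}$, both expected up to logarithms [24].

## References

[1] F. D. M. Haldane, Phys. Lett. A 93 (1983) 464; Phys. Rev. Lett. 50 (1983) 1153.

[2] I. Affleck, F. D. M. Haldane, Phys. Rev. B 36 (1987) 5291; R. Shankar, N. Read, Nucl. Phys. B 336 (1990) 457.

[3] A. B. Zamolodchikov, Al. B. Zamolodchikov, Nucl. Phys. B 379 (1992) 602.

[4] W. Bietenholz, A. Pochinsky, U.-J. Wiese, Phys. Rev. Lett. 75 (1995) 4524.

[5] B. Allés, A. Papa, Phys. Rev. D 77 (2008) 056008, arXiv:0711.1496.

[6] M. Bögli, F. Niedermayer, M. Pepe, U.-J. Wiese, JHEP 04 (2012) 117.

[7] V. Azcoiti, G. Di Carlo, E. Follana, M. Giordano, arXiv:1207.4905; B. Allés, M. Giordano, A. Papa, arXiv:1409.1704.

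[8] W. Tang, X. C. Xie, L. Wang, H.-H. Tu, Phys. Rev. D 104 (2021) 114513; K. Nakayama, L. Funcke, K. Jansen, Y.-J. Kao, S. Kühn, arXiv:2107.14220.

[9] E. Lieb, T. Schultz, D. Mattis, Ann. Phys. 16 (1961) 407; I. Affleck, E. H. Lieb, Lett. Math. Phys. 12 (1986) 57; H. Tasaki, J. Stat. Phys. 170 (2018) 653.

[10] M. Aizenman, B. Nachtergaele, Commun. Math. Phys. 164 (1994) 17.

[11] D. Gaiotto, A. Kapustin, Z. Komargodski, N. Seiberg, JHEP 05 (2017) 091; M. Nguyen, H. Singh, arXiv:2209.12630; N. Read, H. Saleur, arXiv:2606.07041.

[12] N. Seiberg, Phys. Rev. Lett. 53 (1984) 637.

[13] H. Duminil-Copin, V. Sidoravicius, V. Tassion, Commun. Math. Phys. 349 (2017) 47; see also M. Aizenman, H. Duminil-Copin, S. Warzel, arXiv:2002.02543.

[14] I. Affleck, Phys. Rev. Lett. 66 (1991) 2429.

[15] OpenAI, *Exponential decay in two-dimensional classical O(n) models*, preprint (2026); J. Ding, F. Huang, P. Yang, arXiv:2611.04908; R. Li, arXiv:2612.44513.

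[16] A. Nahum, J. T. Chalker, P. Serna, M. Ortuño, A. M. Somoza, arXiv:1104.4096 and arXiv:1308.0144.

[17] B. Berg, M. Lüscher, Nucl. Phys. B 190 (1981) 412.

[18] U. Wolff, arXiv:1001.2231.

[19] T. Asano, J. Phys. Soc. Jpn. 29 (1970) 350; M. Suzuki, M. E. Fisher, J. Math. Phys. 12 (1971) 235. For the tensor formulation see D. Ruelle, Ann. Math. 171 (2010) 589, and B. Wong, S. Bravyi, D. Gosset, Y. Liu, arXiv:2602.03605.

[20] D. G. Wagner, Bull. Amer. Math. Soc. 48 (2011) 53; P. Brändén, Adv. Math. 216 (2007) 302.

[21] C. M. Newman, Commun. Math. Phys. 41 (1975) 1; J. Fröhlich, P.-F. Rodriguez, J. Math. Phys. 53 (2012) 095218; C. Rayudu, J. Takahashi, arXiv:2607.10765.

[22] B. Simon, Commun. Math. Phys. 77 (1980) 111; M. Aizenman, B. Simon, Commun. Math. Phys. 77 (1980) 137.

[23] F. J. Dyson, E. H. Lieb, B. Simon, J. Stat. Phys. 18 (1978) 335; J. Fröhlich, R. Israel, E. H. Lieb, B. Simon, Commun. Math. Phys. 62 (1978) 1.

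[24] I. Affleck, D. Gepner, H. J. Schulz, T. Ziman, J. Phys. A 22 (1989) 511.
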